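# Triangles, Four-Cycles and the Convergence of Random Algebraic Graphs to Erdős–Rényi

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when a latent space graph with $n$ vertices, density $p$ and $d$-dimensional latent vectors is statistically indistinguishable from $\mathsf G(n,p)$. Let $\tau_m$ be the trace of the $m$-th power of the centered and normalized connection. We prove two results.

1. *Hypercube.* The main theorem of Bangachev and Bresler bounds the KL divergence by roughly $n^3\tau_4$ and requires $d\gtrsim n$. We replace this bound by $n^3\tau_3^2+\mathrm{polylog}(n)\,n^4\tau_4^2$, which matches the signed triangle and four-cycle tests. We also allow $d$ as small as $np\cdot\mathrm{polylog}(n)$. For symmetric connections that are dense or $\{0,1\}$-valued, this determines the threshold up to logarithmic factors, and up to constants when triangles dominate.
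2. *Sphere.* For every connection and every $1/n\le p\le 1/2$, the divergence tends to zero when $d\gg(np\log(1/p))^3$. This proves the detection threshold conjecture for random geometric graphs at all these densities, including constant average degree. It was previously known for $p\ge n^{-1+\delta}$.

Both results come from removing observed edges one at a time while a test graph grows.

## 1 Introduction

A *latent space graph* is built from a probability space $\Omega$ and a symmetric *connection* $\sigma:\Omega^2\to[0,1]$ of mean $p$. One draws independent latent vectors $x_1,\dots,x_n\in\Omega$, and then includes each edge $ij$ independently with probability $\sigma(x_i,x_j)$. Let $A$ be the adjacency matrix and $\mathbf P$ its law. We abbreviate
$$\mathsf{KL}=\mathsf{KL}(\mathbf P\,\|\,\mathsf G(n,p)),\qquad \mathsf{TV}=\mathsf{TV}(\mathbf P,\mathsf G(n,p))\le\sqrt{\mathsf{KL}/2}.$$
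The problem is to decide when $\mathsf{TV}\to0$.

We study two latent spaces. On the hypercube $\{\pm1\}^d$ the connection is a function of the coordinatewise product $xy$. This is the *random algebraic graph* of Bangachev and Bresler [BB23]. On the sphere $\mathbb S^{d-1}$ it is a function of $\langle x,y\rangle$. Put
$$\kappa=\frac{\sigma-p}{\sqrt{p(1-p)}},\qquad \gamma(x,y)=\mathbf E_z[\kappa(x,z)\kappa(z,y)],$$
and let $\tau_m$ be the trace of the $m$-th power of the integral operator $\kappa$. On the hypercube, $\tau_m=\sum_S\widehat\kappa(S)^m$. The squared signal-to-noise ratios of the signed triangle and four-cycle counts have order $n^3\tau_3^2$ and $n^4\tau_4^2$.

Throughout, $n$ exceeds an absolute constant and $1/n\le p\le1/2$. We let $\ell$ be the least even integer that is at least $\log n$, and $h(p)=p\log(1/p)$.

### 1.1 Prior Work

**1. The Hypercube.** Liu and Rácz [LR21] bounded $\mathsf{KL}$ by moments of $\gamma$. The main theorem of [BB23, Theorem 3.1] estimates these moments through the largest Fourier coefficient on each level, assuming $d\gtrsim n$. For symmetric connections and $d\gtrsim n\log n$ it gives $\mathsf{KL}\lesssim n^3\tau_4+o(1)$. A bound in terms of influences appears in [BB24]. The inequality of [LR21] cannot get below $n^3\tau_4$. It also ignores the signs of Fourier coefficients, and it fails for indicator connections when $d=o(n)$ [BB23, Section 8.1].

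**2. Hard Thresholds on the Sphere.** For $\sigma=\mathbf 1[\langle x,y\rangle\ge t]$, signed triangles detect the geometry when $d\ll(nh(p))^3$ [BDER16, LMSY22]. The *detection threshold conjecture* says that $\mathsf{TV}\to0$ when $d\gg(nh(p))^3$. Up to logarithms it is also [BB23, Conjecture 1.1].

It was proved for constant $p$ in [BDER16], for $n^{-1/5}\mathrm{polylog}(n)\le p\le1/3$ in [HMS26], and for $p\gtrsim n^{-2/3}/\log n$ in [DMSWX26a]. Most recently, Du, Mao, Sun, Wu and Xu proved it for $p\ge n^{-1+\delta}$ [DMSWX26b]. For $p=\Theta(1/n)$ the best sufficient condition was $d\gg\log^{36}n$ [LMSY22].

**3. Other Connections on the Sphere.** Mao, Wu and Xu [MWX26] treated fixed smooth dense connections and conjectured that $n^3\tau_3^2$ always decides the question. Luo [Luo26] disproved this. For dense polynomial connections of bounded degree, he showed that the three quantities $n^3\tau_3^2$, $n^2\tau_4$ and $n\tau_2/d$ decide it. Huang and Li [HL26] showed that triangles and four-cycles are optimal for several classes of fixed dense connections. The guess that a few small subgraphs suffice also appears in [BB25].

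**4. Borrowed Ideas.** We take from [MWX26] the plan of bounding $\mathsf{KL}$ through posterior means. Self-bounding cavity recursions and truncation to typical degrees appear in [DMSWX26b]. That work removes whole vertices and tracks harmonic polynomials of bounded degree. We remove single edges and track graphs of logarithmic size. The Cauchy–Schwarz step in Lemma 3.3 is standard for signed subgraph densities [Lov11]. Lemma 5.1 is in the spirit of the estimates for intersections of caps in [LMSY22].

### 1.2 Our Results on the Hypercube

Our main theorem, Theorem 3.1, applies to arbitrary connections and uses the same level-by-level data as [BB23]. It is simplest for *isotropic* connections. On the hypercube these are the connections for which $|\widehat\sigma(S)|$ depends only on $|S|$, which includes all symmetric ones. On the sphere we call every connection isotropic.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Let $\sigma$ be isotropic, on the hypercube or the sphere. Suppose that*
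$$n^2\tau_4\le\ell^{-C},\qquad d\ge\ell^C,\qquad d\ge\min\{Cn,\ \ell^Cn\min(p,\tau_2)\}.$$
*Then*
$$\mathsf{KL}\le Cn^3\tau_3^2+\ell^C(n^4\tau_4^2+d^{-2})+n^{-10}.$$
*In particular, $\mathsf{TV}\to0$ if $n^3\tau_3^2\to0$.*

Since $\tau_3^2\le\tau_2\tau_4\le\tau_4$, this contains the criterion $n^3\tau_4\to0$, $d\ge Cn$. It is also close to optimal. Section 6 shows that $\mathsf{TV}\to1$ if $n^3\tau_3^2\to\infty$ or $n^2\tau_4\to\infty$. On the hypercube, the last condition on $d$ is necessary up to logarithms when $\sigma$ is dense or $\{0,1\}$-valued.

Section 4 improves the rates of [BB23] for five families of connections. Corollary 6.3 shows that their conjecture on connections without low and high degree terms is false for $m\ge4$.

### 1.3 Our Results on the Sphere

**Theorem 1.2.** *There is an absolute constant $C$ such that, for every connection on $\mathbb S^{d-1}$ with $d\ge C(nh(p))^3$,*
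$$\mathsf{KL}\le C\,\frac{(nh(p))^3}{d}+n^{-10}.$$

Deleting vertices cannot increase $\mathsf{KL}$, so the theorem extends to $p\ge c/n$ for any fixed $c>0$. This proves the detection threshold conjecture for all $c/n\le p\le1/2$. In particular, the threshold at constant average degree is $d\asymp\log^3n$.

## 2 Notation and Preliminaries

The letter $C$ denotes absolute constants that may change from line to line. The conjugate exponent of $v$ is $v'$. We write $\mathrm e$ for Euler's number and $e$ for a pair of vertices.

A connection is *homogeneous* if it is invariant under a transitive group of measure-preserving maps. Both of our models are homogeneous. In that case
$$\mathbf E_y\kappa(x,y)=0,\qquad \mathbf E_y\kappa(x,y)^2=\tau_2\le1,\qquad \kappa^2\le n,\qquad|\gamma|\le1,\qquad\tau_4=\mathbf E\gamma^2 .$$
Moreover, integrating $\kappa$ around an $m$-cycle with one vertex fixed gives $\tau_m$.

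### 2.1 Fourier Analysis

On the hypercube, write $x^S=\prod_{i\in S}x_i$. For $0\le k\le d/2$, let $\mathcal H_k$ be the span of the $x^S$ with $\min(|S|,d-|S|)=k$, and put $\mathsf d_k=\binom dk$. On the sphere, let $\mathcal H_k$ be the harmonics of degree $k$, and put $\mathsf d_k=\dim\mathcal H_k$. In both cases $\mathsf d_k$ is nondecreasing, and $\mathsf d_k\ge(d/k)^k$ for $k\le d$.

Let $\Pi_k$ be the projection onto $\mathcal H_k$. Then $\gamma=\sum_k\gamma_k$, where $\gamma_k(x,x')=\langle\Pi_k\kappa(x,\cdot),\Pi_k\kappa(x',\cdot)\rangle$.

For $q\ge2$ and $u\ge1$ we have
$$\|f\|_q^2\le2\sum_k(q-1)^k\|\Pi_kf\|_2^2,\qquad\sum_ku^{-k}\|\Pi_kf\|_2^2\le2\|f\|_{1+1/u}^2.\tag{1}$$
On the sphere the first inequality is Beckner's [Bec92]. On the hypercube, write $f=f_1+x^{[d]}f_2$ with $f_1,f_2$ of degree at most $d/2$, and apply Bonami's inequality [Bon70] to each part. The second inequality is the dual of the first.

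Taking $u=\max(1,S/k)$ gives the following. If $\|f\|_1\le a$ and $\|f\|_\infty\le a\mathrm e^S$, then
$$\|\Pi_kf\|_2^2\le2a^2\mathrm e^{2k}\max(1,S/k)^k\qquad(k\ge1).\tag{2}$$

### 2.2 Posterior Means

A *mask* $M$ is a set of pairs of vertices, and $A_M$ is the part of $A$ that it indexes. For a function $\phi$ of the latent vectors, put $Y^M_\phi=\mathbf E[\phi\mid A_M]$. By Jensen's inequality, $\mathbf E(Y^M_\phi)^2$ can only increase if we enlarge $M$ or also condition on latent vectors. The same holds with any nonnegative weight that is a function of $A_M$.

For a graph $F$, write $\kappa_F=\prod_{uv\in F}\kappa(x_u,x_v)$. If $e\notin M$, then
$$\mathbf P(A_e=1\mid A_M)=p+\sqrt{p(1-p)}\,Y^M_{\kappa_e}.$$
Reveal the edges one at a time and bound each conditional divergence by the $\chi^2$ divergence. The chain rule gives
$$\mathsf{KL}\le\binom n2\,\mathbf E(Y^M_{\kappa_e})^2,\qquad M=\{\text{all pairs except }e\}.\tag{3}$$

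## 3 The Main Theorem on Indistinguishability

On the hypercube, put $B_i=\binom di^{1/2}\max_{|S|=i}|\widehat\sigma(S)|$ as in [BB23], and let
$$\beta_k=\frac1{p(1-p)}\sum_{i\in\{k,d-k\}\setminus\{0\}}B_i^2.$$
On the sphere, let $\beta_k=\|\Pi_k\kappa(x,\cdot)\|_2^2$. With the convention $0^0=1$, define the nondecreasing functions
$$\delta_k(m)=\min_{0\le i\le k}\Big(\frac{2mi}d\Big)^{i/2},\qquad\psi(m)=\sum_k\beta_k\delta_k(m).$$

**Theorem 3.1.** *There is an absolute constant $K$ with the following property. Let $\sigma$ be any connection on the hypercube or the sphere, let $d\ge\ell^{30}$, and put $N=n+\ell^6/p$. Suppose that*

- *(i) $n\psi(\ell^{20})\le\ell^{-15}$;*
- *(ii) $\psi(m)\le m/(KN)$ for $\ell^6\le m\le KNh(p)$.*

*Then*
$$\mathsf{KL}\le K\Big(n^3\tau_3^2+\big(n\psi(\ell^{20})\big)^4\Big)+n^{-10}.$$

The function $\psi(m)$ bounds the $m$-th norm of $\gamma$. In applications, (i) says that four-cycles fail, and (ii) is the lower bound on the dimension.

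We deduce the theorem from a statement about all homogeneous connections. Let $x,z_1,\dots,z_n,y_1,y_2,\dots$ be independent points of $\Omega$. Given these, let $a_i\sim\mathrm{Bernoulli}(\sigma(x,z_i))$ be independent. Let $\mu$ be the conditional law of $x$ given $(z_i,a_i)_{i\le n}$, and set
$$\phi_j=\int\kappa(x,y_1)\cdots\kappa(x,y_j)\,\mu(dx).$$

**Theorem 3.2.** *Let $\sigma$ be homogeneous. Suppose that $n\theta\le\ell^{-3}$ and that $\|\phi_j\|_{\ell^3}\le\theta^{j/2}$ for $1\le j\le2\ell$. Then*
$$\mathsf{KL}\le C\big(n^3\tau_3^2+(n\theta)^4\big)+n^{-11}.$$

By Jensen's inequality, the hypothesis also holds with fewer than $n$ samples. Using no samples gives $\|\gamma\|_{\ell^3}\le\theta$. Hence $|\tau_m|\le\tau_4^{m/4}\le\theta^{m/2}$ for $m\ge4$.

The proof has three steps.

1. In Section 3.1 we bound the posterior mean of $\kappa_F$ in terms of a cut of $F$. This gains an extra factor $\theta$ when $F$ has an even cycle.
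2. In Section 3.2 we grow $F$ from a single edge until an even cycle appears. This proves Theorem 3.2.
3. In Sections 3.3 and 3.4 we verify the hypothesis of Theorem 3.2.

### 3.1 Bounding a Test Graph by a Cut

Assume the hypothesis of Theorem 3.2. For a graph $F$ on a subset of $[n]$, let $M_F$ consist of all pairs not contained in $V(F)$. Put $\mathcal N(F)=\mathbf E(Y^{M_F}_{\kappa_F})^2$. A graph is *2-degenerate* if its vertices can be deleted one at a time, each having at most two neighbors when it is deleted.

**Lemma 3.3.** *Let $F$ have $t\le\ell$ vertices. Suppose that a partition $V(F)=I\sqcup J$ has $c$ crossing edges, and that the graph $F_0$ of the remaining edges is 2-degenerate. Then $\mathcal N(F)\le C^t\theta^c$.*

*Proof.* Condition on $A_{M_F}$ and on all latent vectors outside $I$. The vectors $x_u$ with $u\in I$ become independent. Their laws $\mu_u$ are posteriors with $n-t$ samples, and they are jointly independent of $y=x_J$.

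Let $\mu_I=\bigotimes_{u\in I}\mu_u$, and let $\kappa_\times$ be the product over the crossing edges. Define
$$Z(y)=\int\kappa_{F[I]}(x)\kappa_\times(x,y)\,\mu_I(dx),\qquad\Phi(y,y')=\int\kappa_\times(x,y)\kappa_\times(x,y')\,\mu_I(dx),$$
where $y'$ is an independent copy of $y$. Then $\mathcal N(F)\le\mathbf E[\kappa_{F[J]}^2Z^2]$.

Write $Z^{2\ell}$ as an integral over $2\ell$ samples from $\mu_I$ and average over $y$. Cauchy–Schwarz in the samples gives
$$\mathbf E_yZ^{2\ell}\le\Big(\int\kappa_{F[I]}^2\,d\mu_I\Big)^{\ell}\big(\mathbf E_{y,y'}\Phi^{2\ell}\big)^{1/2}.$$
Apply Hölder's inequality with exponents $\ell'$ and $\ell$, first in $y$ and then in $\mu_I$. Integration against $\mu_I$ is a conditional expectation, so
$$\mathcal N(F)\le\|\kappa_{F[J]}^2\|_{\ell'}\,\|\kappa_{F[I]}^2\|_{\ell'}\,\|\Phi\|_{2\ell}=\|\kappa_{F_0}^2\|_{\ell'}\,\|\Phi\|_{2\ell}.$$
The function $\Phi$ is a product over $u\in I$ of copies of $\phi_{2c_u}$, where $c_u$ counts the crossing edges at $u$. Since $2\ell|I|\le\ell^3$, Hölder's inequality gives $\|\Phi\|_{2\ell}\le\theta^c$.

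The graph $F_0$ has at most $2t$ edges. Thus $\|\kappa_{F_0}^2\|_\infty^{1/\ell}\le\mathrm e^{2t}$, and it remains to show that $\mathbf E\kappa_{F_0}^2\le C^t$. We have $\kappa^2\le2(\sigma+p^2)/p$ and $\mathbf E_y\sigma(x,y)\sigma(x',y)=p^2+p(1-p)\gamma(x,x')$. Therefore
$$\mathbf E_y\kappa(x,y)^2\kappa(x',y)^2\le C\qquad\text{whenever }|\gamma(x,x')|\le p.$$
On the event that $|\gamma|\le p$ for all pairs in $V(F)$, we can integrate out the vertices in the order of deletion, at a cost of $C$ each. Since $\|\gamma\|_{\ell^3}\le\theta\le p/\mathrm e$, the complementary event contributes at most $n^{2t}\ell^2\mathrm e^{-\ell^3}\le1$. ∎

An *odd cactus* is a connected graph with no even cycle. Each of its blocks is an edge or an odd cycle.

**Corollary 3.4.** *Let $F$ be an odd cactus with $t\le\ell$ vertices.*

- *(a) $\mathcal N(F)\le C^t\theta^{t-1}$.*
- *(b) Suppose that $t<\ell$, and that $F'$ is obtained from $F$ by adding a vertex $w$ and edges at $w$. If $F'$ has an even cycle, then $\mathcal N(F')\le C^t\theta^{t+1}$.*

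*Proof.* Two-color $F$ along a spanning tree, so that at least $t-1$ edges cross. The tree omits exactly one edge from each cycle, so the other edges form a forest. This proves (a).

For (b), we arrange that two neighbors of $w$ have the same color. This is automatic if $w$ has at least three neighbors. If it has two, they are joined in $F$ by a path of even length, and we choose the tree to contain that path. Give $w$ the opposite color. Now at least $t+1$ edges cross. The remaining graph is a forest plus one vertex, which is 2-degenerate. ∎

### 3.2 Growing the Test Graph

**Lemma 3.5.** *If $e\notin M$, then*
$$\mathbf E(Y^{M+e}_\phi)^2\le(1+36\theta)\,\mathbf E(Y^M_\phi)^2+4\,\mathbf E(Y^M_{\phi\kappa_e})^2+\|\phi\|_\infty^2\,3^{-\ell^3}.$$

*Proof.* Put $\pi=\mathbf P(A_e=1\mid A_M)$. Then
$$\mathrm{Var}(Y_\phi^{M+e}\mid A_M)=\frac{\mathrm{Cov}(\phi,A_e\mid A_M)^2}{\pi(1-\pi)}=\frac{p(1-p)}{\pi(1-\pi)}\big(Y^M_{\phi\kappa_e}-Y^M_\phi Y^M_{\kappa_e}\big)^2.$$
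Let $e=uv$. Condition further on all edges except $e$ and all latent vectors except $x_u$. The conditional mean of $\kappa_e$ is then a copy of $\phi_1$ with $n-2$ samples. Hence $(Y^M_{\kappa_e})^2\le9\theta$ outside an event of probability $3^{-\ell^3}$.

When this bound holds, $|\pi-p|\le p/4$, so the fraction in front is at most $2$. When it fails, we bound the variance by $\|\phi\|_\infty^2$. ∎

*Proof of Theorem 3.2.* Let $\alpha_t$ be the maximum of $\mathcal N(F)$ over odd cacti with $t$ vertices. By (3), $\mathsf{KL}\le n^2\alpha_2$.

Fix an odd cactus $F$ with $2\le t<\ell$ vertices, and a leaf block $B$ of $F$. Let $U$ be $V(B)$ without its cut vertex, or without an arbitrary vertex if $F=B$. Use Lemma 3.5 to remove from $M_F$ all pairs $uw$ with $u\in U$ and $w\notin V(F)$. Since $(1+36\theta)^{n\ell}\le2$, we obtain
$$\mathcal N(F)\le2\,\mathbf E(Y^{M'}_{\kappa_F})^2+8\sum_{u\in U,\ w\notin V(F)}\mathbf E\big(Y^{M_F-uw}_{\kappa_F\kappa_{uw}}\big)^2+\text{error},$$
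where no pair of $M'$ meets $U$.

In the first term, $x_U$ can be integrated out. If $B$ is an edge, the term vanishes. If $B$ is a cycle of length $m$, the term is at most $2\tau_m^2\mathcal N(F-U)$. By Corollary 3.4(a), this is at most $C^t\tau_3^2\theta^{t-3}$ when $m=3$, and at most $C^t\theta^t$ when $m\ge5$.

In each remaining term, use Lemma 3.5 to remove all other pairs between $w$ and $V(F)$. Up to the error, the term is then at most
$$2\sum_{u\in T\subseteq V(F)}4^{|T|-1}\mathcal N(F_T),$$
where $F_T$ is $F$ with $w$ joined to $T$. At most $t$ of the graphs $F_T$ are odd cacti, and these have $|T|\le2$. The others occur only for $t\ge3$, and Corollary 3.4(b) applies to them.

Every test graph has at most $3\ell$ edges, so the errors sum to at most $\mathrm e^{-\ell^3/2}$. Altogether,
$$\alpha_t\le Cnt^2\alpha_{t+1}+C^t\Big(\mathbf 1_{t\ge3}\,\theta^{t-3}(\tau_3^2+n\theta^4)+\mathbf 1_{t\ge5}\,\theta^t\Big)+\mathrm e^{-\ell^3/2}.$$
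Multiply by $n^t$ and iterate from $t=2$ to $t=\ell$. Since $Ct^2n\theta\le C/\ell$, the middle terms sum to at most $C(n^3\tau_3^2+(n\theta)^4)$. By Corollary 3.4(a), the final term is at most $(C\ell^2)^\ell\,n\,(n\theta)^{\ell-1}\le n^{-12}$. The accumulated errors are smaller still. ∎

### 3.3 Moments of a Single Level

On the hypercube, the next lemma follows the symmetrization and degree reduction in [BB23, Sections 3.1 and 3.3].

**Lemma 3.6.** *For even $m$ and $0\le i\le k$, we have $\|\gamma_k\|_m\le\beta_k(2mi/d)^{i/2}$. In particular, $\|\gamma\|_m\le\psi(m)$.*

*Proof.* On the hypercube, $\mathbf E\gamma_k^m$ is a polynomial with nonnegative coefficients in the numbers $\widehat\kappa(S)^2$. Let $s_k$ be the average of $x^S$ over $|S|=k$, so that $|s_{d-k}|=|s_k|$. Increasing each coefficient to the maximum on its level gives $\|\gamma_k\|_m\le\beta_k\|s_k\|_m$.

Now $s_k$ is the average, over $|T|=k-i$, of $x^T$ times the polynomial $s_i$ in the variables outside $T$. Bonami's inequality gives
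$$\|s_k\|_m\le m^{i/2}\binom{d-k+i}i^{-1/2}\le(2mi/d)^{i/2}.$$

On the sphere, $\gamma_k=\beta_kP_k(\langle x,x'\rangle)$, where $P_k$ is the Gegenbauer polynomial with $P_k(1)=1$. Laplace's formula [Mül66] says that $P_k(v_1)=\mathbf E[(v_1+\sqrt{-1}\,v_2)^k\mid v_1]$ for $v$ uniform on $\mathbb S^{d-1}$. With $a=mi/2$, it follows that
$$\|P_k\|_m^m\le\mathbf E(v_1^2+v_2^2)^a\le a!\,(2/d)^a\le(mi/d)^a.\qquad∎$$

### 3.4 Putting It All Together

*Proof of Theorem 3.1.* Put $\psi_0=\psi(\ell^{20})$, $R=\ell^6$ and $q=4R$. We verify the hypothesis of Theorem 3.2 with $\theta=C\psi_0+n^{-5}$. Note that $N\le2nR$.

The $a_i$ are marginally independent $\mathrm{Bernoulli}(p)$ variables. With probability at least $1-\mathrm e^{-R}$, at most $2np+R\le2Np$ of them equal $1$. Fix such a vector $a$, and put $\xi_i=(a_i-p)/\sqrt{p(1-p)}$. Then $\sum_i\xi_i^2\le3N$.

For $0\le j\le2\ell$, define
$$U_j=\sum_{S\subseteq[n]}\xi^S\,g_{|S|+j}(z_S,y_1,\dots,y_j),\qquad g_s(w_1,\dots,w_s)=\mathbf E_x\prod_{i\le s}\kappa(x,w_i).$$
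By Bayes' rule, $\phi_j=U_j/U_0$, and $U_0$ is the density of $z$ given $a$. Until the last step we take $z$ to be uniform. The summands of $U_j$ are then orthogonal, and $\|g_s\|_2^2=\mathbf E\gamma^s$. Write $E_m=\sum_{|S|=m}(\xi^S)^2\le(3N)^m/m!$.

*Large sets.* Let $m>10R$. If $m\le KNh(p)$, then (ii), Lemma 3.6 and $|\gamma|\le1$ give
$$E_m\,\mathbf E\gamma^{m+j}\le(3\mathrm eN/m)^m\big(m/(KN)\big)^{m-1}\le\mathrm e^{-m/2}.$$
If $m>KNh(p)$, then
$$E_m\le\mathrm e^{-m}\prod_i(1+\mathrm e\xi_i^2)\le\mathrm e^{-m}(4/p)^{2Np}\mathrm e^{6np}\le\mathrm e^{-m/2}.$$
So the sets with $|S|>10R$ contribute at most $3\mathrm e^{-5R}$ to $\|U_j\|_2^2$.

*High levels.* Let $g_s'$ be the projection of $g_s$ onto levels at most $\ell^8$ in every variable, and put $\gamma_>=\sum_{k>\ell^8}\gamma_k$. Then
$$\|g_s-g'_s\|_2^2\le s\,\mathbf E[\gamma^{s-1}\gamma_>]\le s\|\gamma_>\|_2.$$
Since $d\ge\ell^{30}$, the expression minimized in $\delta_k(\ell^{20})$ decreases for $i\le\ell^8$. So for $k>\ell^8$ the minimizing $i$ is at least $\ell^8$. Lemma 3.6 with this $i$ and $m=2$ gives $\|\gamma_>\|_2\le\mathrm e^{-\ell^8}\psi_0$.

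Let $U_j'$ be the sum over $|S|\le10R$, with $g'$ in place of $g$. As $\sum_{m\le10R}E_m\le\mathrm e^{30\ell^7}$, we conclude that
$$\|U_j-U_j'\|_2^2\le4\mathrm e^{-5R}.$$

*The main part.* The first inequality in (1) tensorizes by Minkowski's inequality. It gives $\|g'_s\|_q^2\le\mathbf E\tilde\gamma^s$, where $\tilde\gamma=2\sum_{k\le\ell^8}q^k\gamma_k$. We have $s\le11R$ and $11Rq^2\le\ell^{20}$. Lemma 3.6 with $i=k$ therefore gives $\|\tilde\gamma\|_{11R}\le2\psi_0$.

We use the inequality $\|X+Y\|_q^2\le\|X\|_q^2+(q-1)\|Y\|_q^2$, which holds whenever $\mathbf E[Y\mid X]=0$ [Rio09]. Applying it to one $z_i$ at a time gives
$$\|U_j'\|_q^2\le\sum_mq^mE_m(2\psi_0)^{m+j}\le(2\psi_0)^j\sum_m(6qN\psi_0)^m.$$
By (i), $6qN\psi_0\le48\ell^{-3}$. Hence $\|U'_j\|_q^2\le2(2\psi_0)^j$, and in the same way $\|U_0'-1\|_q^2\le C\ell^{-3}$.

*Conclusion.* By Markov's inequality, outside a set of uniform measure $C\mathrm e^{-3R}$ we have
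$$U_0\ge\tfrac12,\qquad|U_j|\le2\mathrm e\,(2\psi_0)^{j/2}+\mathrm e^{-R}.$$
Since $\|U_0\|_2\le2$, this set has probability at most $\mathrm e^{-R}$ under the true law of $z$ given $a$. On the exceptional events we use $|\phi_j|\le n^{j/2}$. Thus, for $1\le j\le2\ell$,
$$\|\phi_j\|_{\ell^3}\le4\mathrm e\,(2\psi_0)^{j/2}+2\mathrm e^{-R}+2n^{\ell}\mathrm e^{-\ell^3}\le\theta^{j/2}.$$
Theorem 3.2 completes the proof. ∎

## 4 Applications of the Main Theorem

### 4.1 Isotropic Connections

For isotropic $\sigma$ we have $\beta_k=\|\Pi_k\kappa(x,\cdot)\|_2^2$, so $\sum_k\beta_k=\tau_2\le1$. Apply (1) to $\sigma(x,\cdot)$ with $u=\max(1,\log(1/p))\le\ell$. This gives
$$\beta_k\le Cp\,u^k.\tag{4}$$
Use (4) for $k\le\ell$, and $\sum_k\beta_k\le1$ with $p\ge\mathrm e^{-\ell}$ for $k>\ell$. For $i\in\{1,3\}$ and $m\le d/(C\ell^3)$ we obtain
$$\sum_{k\ge i}\beta_k\delta_k(m)\le Cp\,(m\ell^3/d)^{i/2}.\tag{5}$$
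We also have $|\tau_m|\le\sum_k\beta_k^{m/2}\mathsf d_k^{1-m/2}$. For $d\ge\ell^{30}$ and $m\in\{3,4\}$, the same splitting gives
$$|\tau_m|\le C\sum_{k\le2}\beta_k^{m/2}d^{k(1-m/2)}+p^{m/2}\ell^Cd^{3(1-m/2)}.\tag{6}$$

*Proof of Theorem 1.1.* For $k\le2$ we have $\tau_4\ge\beta_k^2/(2d^k)$. These levels therefore contribute at most $Cm\sqrt{\tau_4}$ to $\psi(m)$. By the assumption on $\tau_4$, this is small enough for (i) and (ii).

Let $\psi_{\ge3}$ be the contribution of the remaining levels. Then
$$\psi_{\ge3}(m)\le\tau_2\min\{4m/d,\ (6m/d)^{3/2}\}.$$
This bound verifies (ii) if $d\ge\ell^Cn\tau_2$. It also does so if $d\ge Cn$ and $np\ge\ell^6$, since then $N\le2n$. In all other cases $d\ge\ell^Cnp$, and (5) verifies (ii).

In every case the same bounds give $n\psi_{\ge3}(\ell^{20})\le\ell^{36}/\sqrt d$. So (i) holds, and Theorem 3.1 gives the claim. ∎

**Corollary 4.1.** *Let $\sigma$ be isotropic. Suppose that $d\ge\max\{\ell^C,(nh(p))^3\}$ and $n\beta_0\le\ell^{-16}$. Then*
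$$\mathsf{KL}\le C\Big(\frac{(nh(p))^3}d+(n\beta_0)^3\Big)+n^{-10}.$$

*Proof.* By (5), $\psi(m)\le\beta_0+Cp\sqrt{m\ell^3/d}$ for $m\le d/(C\ell^3)$. Since $np\le2d^{1/3}$, conditions (i) and (ii) hold. Moreover,
$$(n\psi(\ell^{20}))^4\le C(n\beta_0)^4+C\ell^{46}(np)^4/d^2.$$
This is within the claimed bound. By (4) and (6), so is $n^3\tau_3^2$. ∎

### 4.2 Examples on the Hypercube

The table lists sufficient conditions for $\mathsf{TV}\to0$. The last three rows take $p$ constant. The half-negated majority is the majority function with half of its inputs negated.

| Connection | [BB23], with $d\gtrsim n\log n$ | Here, with $d\ge\ell^C$ |
|---|---|---|
| Hard threshold | $d\gg n^3p^2\log^2(1/p)$ | $d\gg(nh(p))^3$ |
| Double threshold, $d$ even | $d\gg n^{3/2}p\log^2(1/p)$ | $d\gg(np)^{3/2}\log^3(1/p)$ |
| Symmetric, $\frac1{r\sqrt d}$-Lipschitz | $d\gg n^3/r^4$ | $d\gg n^3/r^6$ |
| Union of $s$ intervals | $d\gg n^3+n^{3/2}s^2$ | $d\gg n^3+ns^2\ell^C$ |
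| Half-negated majority | $d\gg n^3$ | $d\ge n^2\ell^C$ |

Each row follows from Theorem 1.1, the trace bounds above, and these estimates from [BB23, Sections 4.1 and 6.2]:

- Both thresholds have $\beta_0\le Ch(p)/d$. The double threshold also has $\beta_1=0$.
- Lipschitz connections have $\tau_2\le C/r^2$ and $\beta_0\le C/(r^2d)$.
- Unions of $s$ intervals have $\beta_0\le Cs^2/d$.
- The half-negated majority has $\beta_0=\tau_3=0$.

## 5 The Sphere in Polylogarithmic Dimension

On the sphere $\beta_0=0$, so Corollary 4.1 proves Theorem 1.2 when $d\ge\ell^C$. We may therefore assume that $d\le\ell^{O(1)}$. Then $\Delta:=np\le\ell^{O(1)}$ and $\log(1/p)\ge\ell/2$.

In this range we cannot afford to lose logarithms. Vertices of unusually large degree also spoil the a priori bound used in Lemma 3.5. We will instead feed the product term of that lemma back into the recursion, with a weight that records degrees.

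Set
$$b=10^5,\qquad r=b\Delta\ell,\qquad\rho=r\sqrt{\ell/d},\qquad\epsilon=r^3/d.$$
It suffices to show that $\mathsf{KL}\le C\epsilon$ when $\epsilon$ is below an absolute constant. We will use
$$\rho\ge1/n,\qquad\Delta\rho^2\le\epsilon,\qquad\ell^3/d\le\rho^2/\Delta^2.$$
Put $\eta=\sigma/p-1$ and $\bar\eta=\eta+2$. Then $|\eta|\le n$ and $\bar\eta\ge\max(1,|\eta|)$. We write $\eta_y=\eta(\cdot,y)$, and $\eta[f]$ for the integral operator applied to $f$. Note that $\|\eta_y\|_{\ell'}$ and $\|\bar\eta_y\|_{\ell'}$ are at most $C$.

### 5.1 Smoothing Estimates

Let $\Gamma_f(y,z)=\int f\eta_y\eta_z$ and $\Gamma=\Gamma_1$. Let $\nu$ be the measure $\bar\eta(y,z)\,dy\,dz$.

**Lemma 5.1.**

- *(a) For $\ell\le u,v\le10r$, we have $\|\eta[f]\|_u\le C\sqrt{uv\ell/d}\,\|f\|_{v'}$.*
- *(b) For $\ell\le v\le5r$, the function $y\mapsto\|f\eta_y\|_{(2v)'}$ has $L^{2v}$ norm at most $C\|f\|_{v'}$.*
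- *(c) $\|\Gamma_f\|_{L^3(\nu)}\le C\sqrt{\ell^3/d}\,\|f\|_{(2r)'}$.*

*Proof.* Write $\bar k=\max(k,\ell)$. If $\|F\|_1\le a$ and $\|F\|_\infty\le an^2$, then (2) gives
$$\|\Pi_kF\|_2^2/\mathsf d_k\le a^2(C\bar k/d)^k\qquad(1\le k\le d).\tag{7}$$
Next suppose that $\|f\|_{v'}\le1$. The part of $f$ where $|f|>\mathrm e^{10v\ell}$ has $L^1$ norm at most $n^{-10}$. It changes the quantities in (a) and (c) by at most $Cn^{-8}$, so we discard it. By (1) for $k\le\ell$ and (2) for $k>\ell$, the remaining part satisfies
$$\|\Pi_kf\|_2^2\le2\big(C\max(1,v\ell/\bar k)\big)^k,\qquad\|f\|_2^2\le\mathrm e^{10v\ell}.\tag{8}$$

(a) We bound $\langle g,\eta[f]\rangle$ for $\|g\|_{u'}\le1$, truncating $g$ in the same way. The eigenvalue of $\eta$ on $\mathcal H_k$ is zero for $k=0$, and its square is $\|\Pi_k\eta_y\|_2^2/\mathsf d_k$. Put $k_0=10\max(u,v)\ell$.

By (7) and (8), level $k\in[1,k_0]$ contributes at most $(Cuv\ell/d)^{k/2}$. These terms decay geometrically, because $uv\ell/d\le100\epsilon$. The higher levels together contribute at most $n(k_0/d)^{k_0/2}\mathrm e^{k_0}\le n^{-10}$.

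(b) Put $s=(2v)'$, so that $s^2\le v'$. We have $\|f\eta_y\|_s^s\le n^{s-1}\bar\eta[|f|^s](y)$, and $n^{s-1}\le\mathrm e$. By (a),
$$\|\bar\eta[|f|^s]\|_{2v}\le C\||f|^s\|_s\le C\|f\|_{v'}^s.$$

(c) Normalize $\|f\|_{(2r)'}=1$. For fixed $y$, Hölder's inequality bounds the $L^6(\bar\eta_y\,dz)$ norm by $C$ times the $L^{6\ell}(dz)$ norm. Since $\Gamma_f(y,\cdot)=\eta[f\eta_y]$, parts (a) and (b) give
$$\|\Gamma\|_{L^6(\nu)}^2\le C\ell^3/d,\qquad\|\Gamma_f\|_{L^6(\nu)}^2\le Cr\ell^2/d.$$
Let $\Gamma^\circ=\Gamma_f-(\int f)\Gamma$ and $F_{y,z}=\eta_y\eta_z$. The measure $\nu$ is rotation invariant, so Schur orthogonality gives
$$\|\Gamma^\circ\|_{L^2(\nu)}^2=\sum_{k\ge1}c_k\|\Pi_kf\|_2^2,\qquad c_k=\frac1{\mathsf d_k}\int\|\Pi_kF_{y,z}\|_2^2\,d\nu.$$
We can apply (7) to $F_{y,z}$ with $a=4+\Gamma(y,z)$. With (8), and treating $k>20r\ell$ as in (a), the terms with $k\ge2$ sum to at most $C(r\ell/d)^2$.

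For $k=1$, we have $\|\Pi_1F_{y,z}\|_2=|w|$, where $w=\sqrt d\int xF_{y,z}(x)\,dx$. By symmetry, $w$ is parallel to $y+z$ and $\langle w,y\rangle=\langle w,z\rangle$. Hence $|w|\le2|\langle w,y\rangle|$ unless $|y+z|<1$. That event has probability at most $\mathrm e^{-d/8}$ and is negligible.

Now $\langle w,y\rangle=\eta[G_y](z)$, where $G_y(x)=\sqrt d\langle x,y\rangle\eta_y(x)$. Hölder's inequality gives $\|G_y\|_{(2\ell)'}\le C\sqrt\ell$. So (a) gives $c_1\le C\ell^4/d^2$. Using $d\ge r^3$ and $\ell\le r$, we get
$$\|\Gamma^\circ\|_{L^2(\nu)}^2\le C(r\ell^4+r^2\ell^2)/d^2\le C\ell^3/(rd).$$
Finally, $\|\Gamma^\circ\|_{L^3(\nu)}^2\le\|\Gamma^\circ\|_{L^2(\nu)}\|\Gamma^\circ\|_{L^6(\nu)}\le C\ell^3/d$. ∎

### 5.2 Posterior Means of Paths

Label the vertices $0,1,\dots,n-1$ and fix $1\le m\le\ell$. Let $O$ be the set of vertices larger than $m$, and let $M_m$ consist of the pairs that meet $O$. For a mask $M\subseteq M_m$, put $Z_\phi=\mathbf E[\phi\mid x_O,A_M]$.

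Given $(x_O,A_M)$, the vectors $x_0,\dots,x_m$ are independent, with densities $\mu_i$. Let $D_i$ count the edges of $A_M$ at $i$. Let $\Lambda_i$ be the likelihood ratio of the observed row of $i$ given $x_O$, relative to independent $\mathrm{Bernoulli}(p)$ entries. By Bayes' rule, $\mu_i$ is at most the reciprocal of the conditional probability of that row. Hence
$$\|\mu_i\|_{r'}\le\chi_i:=\|\mu_i\|_\infty^{1/r}\le\mathrm e\cdot\exp\Big(\frac{D_i}{b\Delta}\Big)\Lambda_i^{-1/r}.\tag{9}$$
The rows are independent given $x_O$, so any product of distinct $\Lambda_i^{-1}$ has mean at most $1$. Put $W=\prod_{i\le m}\chi_i$, and note that each $\chi_i\ge1$.

**Lemma 5.2.** *There is an event $\mathcal C$ with $\mathbf P(\mathcal C^c)\le n^{-100\ell}$ such that $\mathbf 1_{\mathcal C}W$ and $\mathbf 1_{\mathcal C}\exp\big(\frac4{b\Delta}\sum_{i\le m}D_i\big)$ have $L^{100}$ norm at most $C^m$.*

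*Proof.* Let $\mathcal C$ be the event that $\Gamma(x_i,x_{i'})\le n^{1/4}$ for all $i<i'\le m$. Lemma 5.1(a) gives $\|\Gamma\|_r\le1$, which implies the probability bound.

Put $a=\mathrm e^{1/(5\Delta)}-1\le1/\Delta$. On $\mathcal C$, the mean over $y$ of a product of two or more of the $\sigma(x_i,y)$ is at most $p^2(1+n^{1/4})$. Therefore
$$\mathbf E_y\prod_{i\le m}(1+a\sigma(x_i,y))\le1+a(m+1)p+2(1+a)^{m+1}p^2n^{1/4}\le1+\frac{m+2}n.$$
The vertices of $O$ contribute independently given $x_0,\dots,x_m$. So $\mathbf E[\mathbf 1_{\mathcal C}\exp(\sum_iD_i/(5\Delta))]\le\mathrm e^{m+2}$. The claim for $W$ follows from (9) and Cauchy–Schwarz. ∎

The nonnegative variables whose means we estimate below are at most $n^{20\ell}$. The event $\mathcal C^c$ therefore contributes a negligible amount, and we omit it.

For $0\le j\le m$, let $\eta_{[j,m]}$ be the product of $\eta$ along the path $j,j+1,\dots,m$. Define $g_j=1$ and $g_{i+1}=\eta[\mu_ig_i]$. By Hölder's inequality and Lemma 5.1(a),
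$$\|\mu_ig_i\|_{(2r)'}\le\chi_i\|g_i\|_{2r},\qquad\|g_{i+1}\|_{2r}\le C\rho\,\chi_i\|g_i\|_{2r}.\tag{10}$$
If $\{m,m+1\}\notin M$, then $\mu_m$ is independent of $x_{m+1}$. In that case Lemma 5.1(b) shows that
$$H:=\|\mu_m\eta_{x_{m+1}}\|_{(2r)'}/\chi_m\qquad\text{satisfies}\qquad\|H\|_{2r}\le C.$$
We obtain
$$|Z_{\eta_{[j,m]}}|\le(C\rho)^{m-j}\prod_{i=j}^m\chi_i,\qquad|Z_{\eta_{[j,m+1]}}|\le(C\rho)^{m-j}H\prod_{i=j}^m\chi_i,\tag{11}$$
where the second bound assumes $\{m,m+1\}\notin M$.

We also need these bounds with high probability. Put $t=m-j+1$ and
$$\zeta=\min\Big\{C^t\rho^{m-j}\exp\Big(\frac1{b\Delta}\sum_{i=j}^mD_i\Big),\ n^t\Big\}.$$
Let $\phi$ be either test function in (11). By (9) and Markov's inequality, $|Z_\phi|$ exceeds half of the first term in $\zeta$ with probability at most $2\mathrm e^{-rt}$. Since $|\phi|\le n^t$ and $\rho\ge1/n$, a second use of Markov's inequality gives
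$$\mathbf P(|Y^M_\phi|>\zeta)\le n^{-bt/2}.\tag{12}$$
After enlarging $C$, this remains true if one pair is ignored when the $D_i$ in $\zeta$ are computed.

### 5.3 Putting It All Together

**Lemma 5.3.** *If $e\notin M$ and $\zeta\ge0$ is a function of $A_M$, then*
$$\mathrm{Var}(Y_\phi^{M+e}\mid A_M)\le16p\big((Y^M_{\phi\eta_e})^2+\zeta^2(Y^M_{\eta_e})^2\big)+4\|\phi\|_\infty^2\,\mathbf P(|Y^{M+e}_\phi|>\zeta\mid A_M).$$

*Proof.* Let $Y^0$ and $Y^1$ be the two possible values of $Y^{M+e}_\phi$. Put $\pi=\mathbf P(A_e=1\mid A_M)=p(1+Y^M_{\eta_e})$. The variance equals $\pi(1-\pi)(Y^1-Y^0)^2$.

If either value exceeds $\zeta$ in absolute value, the last term suffices. Otherwise, if $\pi>2p$, then $\pi\le2p(Y^M_{\eta_e})^2$, and the middle term suffices. If $\pi\le2p$, use the identity
$$Y^M_{\phi\eta_e}=(1-p)(Y^1-Y^0)+Y^M_{\eta_e}\big((1-p)Y^1+pY^0\big).\qquad∎$$

*Proof of Theorem 1.2.* For a mask $M$, define the weight
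$$\omega_j(M)=\min\Big\{\exp\Big(\frac{4\sum_{i<j}D_i+2D_j}{b\Delta}\Big),\ n^{6j}\Big\}.$$
It is nondecreasing in $M$, and $\omega_0=1$. For $j<m$ and a suitable constant $C_0$, we have
$$\omega_j\zeta^2\le(C_0\rho)^{2(m-j)}\omega_m.\tag{13}$$
Put $w=m+1$ and $M_m^-=M_m-\{m,w\}$. Define
$$a(j,m)=\mathbf E\big[\omega_j(M_m)(Y^{M_m}_{\eta_{[j,m]}})^2\big]\quad(j<m),\qquad a'(j,m)=\mathbf E\big[\omega_j(M^-_m)(Y^{M_m^-}_{\eta_{[j,m+1]}})^2\big]\quad(j\le m).$$
By (3), $\mathsf{KL}\le n\Delta\,a(0,1)$. Assume $m<\ell$ in the next two steps.

Whenever we apply Lemma 5.3, we bound its last term using (12), Lemma 5.2 and Cauchy–Schwarz. The weighted mean of that term is at most $C^m\rho^{2(m-j)}n^{-10}$.

*Step 1: extending the path.* In $a(j,m)$, use Lemma 5.3 to remove the pairs at vertex $m$ one at a time. The weight does not involve these pairs. When all are gone the posterior mean is zero, because $m$ is a leaf of the path.

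Each pair produces two terms. Apply (13) to the second. Then enlarge the mask in both terms and relabel the new vertex as $w$. This gives
$$a(j,m)\le16\Delta\,a'(j,m)+16\Delta(C_0\rho)^{2(m-j)}a'(m,m)+C^m\rho^{2(m-j)}/n.\tag{14}$$

*Step 2: removing the chords.* We claim that, for $j\le m$,
$$a'(j,m)\le2a(j,m+1)+C^m\rho^{2(m-j)}/(n\Delta).\tag{15}$$
The masks $M_m^-$ and $M_{m+1}$ differ by the *chords* $\{i,w\}$ with $i<m$.

Unless at least two chords are edges of $A$, we have $\omega_j(M_m^-)\le2\omega_j(M_{m+1})$. The exceptional event has probability at most $m^2p^2$. By (11), Lemma 5.2 and Hölder's inequality, it contributes at most $C^m\rho^{2(m-j)}p^{3/2}$. This is within the claimed error.

So we may use the weight $\omega=\omega_j(M_{m+1})$, which involves no chord. Put $\phi=\eta_{[j,m+1]}$. Remove the chords by Lemma 5.3, in increasing order of $i$. Let $M$ be the mask just after $e=\{i,w\}$ has been removed. Since $p=\Delta/n$, it suffices to show that
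$$\mathbf E[\omega\zeta^2Z_{\eta_e}^2]+\mathbf E[\omega Z_{\phi\eta_e}^2]\le C^m\rho^{2(m-j)}/\Delta^2.\tag{16}$$

We have $Z_{\eta_e}=\eta[\mu_i](x_w)$, and $\mu_i$ is independent of $x_w$. Lemma 5.1(a) with $u=\ell$ and $v=r$ gives
$$\|Z_{\eta_e}/\chi_i\|_\ell^2\le Cr\ell^2/d\le C\rho^2/\Delta\le C/\Delta^2.$$
With Lemma 5.2 and Hölder's inequality, this bounds the first term in (16). If $i<j$, then $Z_{\phi\eta_e}=Z_\phi Z_{\eta_e}$. The second term is then bounded in the same way, using (11).

Now suppose that $j\le i<m$, so that $e$ closes a cycle. Put $f=\mu_ig_i$. All chords at vertices up to $i$ have been removed, so $f$ is independent of $x_w$. We have
$$Z_{\phi\eta_e}=\int\mu_{i+1}(z)\,G(z)\,\Gamma_f(z,x_w)\,dz.$$
Here $G=\eta_{x_w}$ if $i+1=m$. Otherwise $G$ is obtained by integrating along the path from $w$ through $m,m-1,\dots,i+2$. In that case, as in (10),
$$\|G\|_{2r}\le(C\rho)^{m-i-1}H\chi_{i+2}\cdots\chi_m.$$
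Define
$$T=\|f\|_{(2r)'}^{-3}\int\mu_{i+1}(z)\,\bar\eta(z,x_w)\,|\Gamma_f(z,x_w)|^3\,dz,$$
with $T=0$ if $f=0$. Given $x_O$ and $f$, the posterior density $\mu_{i+1}$ has mean $1$ at every point. Averaging next over $x_w$ and applying Lemma 5.1(c), we get $\mathbf ET\le C(\ell^3/d)^{3/2}$.

By Hölder's inequality,
$$|Z_{\phi\eta_e}|\le T^{1/3}\|f\|_{(2r)'}\Big(\int\mu_{i+1}|G|^{3/2}\bar\eta_{x_w}^{-1/2}\Big)^{2/3}.$$
The last factor is at most $(H\chi_m)^{2/3}$ if $i+1=m$, and at most $\chi_{i+1}\|G\|_{2r}$ otherwise. In both cases (10) gives
$$|Z_{\phi\eta_e}|\le T^{1/3}(C\rho)^{m-j-1}(1+H)W.$$
Hölder's inequality with exponents $3/2$ and $3$, together with Lemma 5.2, now yields
$$\mathbf E[\omega Z_{\phi\eta_e}^2]\le C^m\rho^{2(m-j-1)}\ell^3/d\le C^m\rho^{2(m-j)}/\Delta^2.$$
This proves (16), and hence (15).

*Step 3: summing.* Let
$$u_m=\max_{j<m}\Delta^m(C_0\rho)^{2j}a(j,m).$$
By (14), (15) and $\Delta\rho^2\le\epsilon$,
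$$u_m\le Cu_{m+1}+(C\epsilon)^m/n.$$
By (11) and Lemma 5.2, $u_\ell\le(C\epsilon)^\ell$. For small $\epsilon$ it follows that $u_1\le C\epsilon/n$. Therefore $\mathsf{KL}\le nu_1\le C\epsilon$. ∎

## 6 Detection

We now show that the conditions of Theorem 1.1 cannot be weakened by much. The tests are standard; see [BDER16, BB23, Luo26]. Write $\xi_e=(A_e-p)/\sqrt{p(1-p)}$.

### 6.1 Signed Cycles

**Proposition 6.1.** *If $\sigma$ is homogeneous and $n^3\tau_3^2+n^2\tau_4\to\infty$, then $\mathsf{TV}\to1$.*

*Proof.* Let $S_m$ be the sum of $\prod_e\xi_e$ over all $m$-cycles. Under $\mathsf G(n,p)$ it has mean zero and variance $O(n^m)$. Under $\mathbf P$ its mean is of order $n^m\tau_m$.

Given the latent vectors, $\xi_e^2$ has mean $1+c\kappa_e\le1/p$, for a constant $0\le c\le\sqrt n$. By homogeneity, cycles that share at most one vertex are uncorrelated. Hence
$$\mathrm{Var}\,S_3\le C(n^3+n^{9/2}|\tau_3|+n^5\tau_4).$$

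For two four-cycles, we bound the mean of the product by the number of shared vertices. Let $\kappa^{(3)}$ be the kernel of the operator cube. Since $\|\kappa\|_{\rm op}^2\le2p$, we have $\|\kappa^{(3)}\|_2^2\le2p\tau_4$.

- *Two vertices.* The mean is $\mathbf E(1+c\kappa)(\kappa^{(3)})^2$, $\mathbf E\kappa\kappa^{(3)}\gamma^2$ or $\mathbf E\gamma^4$. Each is at most $2\tau_4$.
- *Three vertices.* The mean is at most $\mathbf E(1+c^2\gamma)\gamma^2$ or $n(\mathbf E|\kappa\gamma|)^2$. Each is at most $2n\tau_4$.
- *Four vertices.* By Cauchy–Schwarz, the mean is at most $1+c^4\tau_4$.

So $\mathrm{Var}\,S_4\le C(n^4+n^6\tau_4)$. Pass to a subsequence on which $n^2\tau_4$ either diverges or stays bounded. Chebyshev's inequality applies to $S_4$ in the first case and to $S_3$ in the second. ∎

### 6.2 Statistical Detection in Low Dimension

**Proposition 6.2.** *On the hypercube, $\mathsf{TV}\to1$ in each of the following cases:*

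- *$\sigma$ is $\{0,1\}$-valued and $d=o(nh(p))$;*
- *$p$ is bounded below and $d=o(n\tau_2)$.*

*Proof.* The first case is [BB23, Theorem 7.5]. In the second case, reject $\mathsf G(n,p)$ if some $X\in\Omega^n$ satisfies
$$\sum_e\kappa_e(X)^2\le n^2\tau_2\qquad\text{and}\qquad\sum_e\xi_e\kappa_e(X)\ge n^2\tau_2/4.$$
Under $\mathbf P$, take $X$ to be the true latent vectors. Both sums then have pairwise independent terms of mean $\tau_2$ and variance $O(\tau_2)$. So the test rejects with probability $1-o(1)$. Under $\mathsf G(n,p)$, Hoeffding's inequality bounds the probability of rejection by $2^{nd}\exp(-\Omega(n^2\tau_2))=o(1)$. ∎

Bangachev and Bresler conjectured that $d=\tilde\Omega(n^{3/m})$ suffices for a symmetric connection with no Fourier weight on levels $1,\dots,m-1$ and $d-m+1,\dots,d$ [BB23, Section 4.1.4]. Luo [Luo26] found a similar obstruction to the following one on the sphere.

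**Corollary 6.3.** *For such connections, $\mathsf{TV}\to0$ if $d\gg n^{3/m}$ and $d\ge Cn$. For every fixed $m$, there are such connections for which $\mathsf{TV}\to1$ whenever $d\to\infty$ is even and $d=o(n)$. The conjecture is therefore false for $m\ge4$.*

*Proof.* We have $\tau_3^2\le\tau_4\le\binom dm^{-1}$, so Theorem 1.1 gives the first claim.

For the second, let $|x|$ count the coordinates of $x$ equal to $-1$. For even $d$, all Fourier coefficients of $(-1)^{\binom{|x|}2}$ equal $\pm2^{-d/2}$ [O'D14, Chapter 6]. Delete the levels within distance $m+1$ of $0$ or $d$, and call the result $f$. The deletion changes the function by $o(1)$ uniformly. Thus $\sigma=\frac12+\frac14f$ is a symmetric connection with $p=\frac12$ and $\tau_2\to\frac14$. Apply Proposition 6.2. ∎

## 7 Discussion and Future Directions

Theorem 1.2 is sharp for hard thresholds. Theorem 1.1 falls short of the cleanest possible statement in two ways.

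**1. Logarithmic Factors.** For dense isotropic connections we expect that $\mathsf{TV}\to0$ as soon as $n^3\tau_3^2$, $n^2\tau_4$ and $n\tau_2/d$ all tend to zero. We need a polylogarithmic margin in the second quantity, and in the third unless $d\ge Cn$. We also need $d\ge\ell^C$. The results of [Luo26, HL26] have no such losses within their classes of connections, so ours do not imply theirs. The losses come from Hölder's inequality in Lemma 3.3, from counting cacti, and from hypercontractivity.

**2. Sparse Soft Connections.** Our condition on the dimension involves $n\min(p,\tau_2)$. We show that it is necessary only for dense or $\{0,1\}$-valued connections on the hypercube. In general, the natural candidate is $n$ times the mutual information between an edge and its two latent vectors. We do not know whether that weaker condition suffices.
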